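\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tot}{\operatorname{tot}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Defects}{\mathrm{Defects}}
\newcommand{\Excess}{\mathrm{Excess}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Active Phase for Manna's Sandpile on $\mathbb{Z}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
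\keywords{Manna model, non-abelian sandpile, absorbing-state phase transition}

\begin{abstract}
We show that Manna's original sandpile, which is not abelian, has an absorbing-state phase transition in every dimension. It fixates at densities below $1/2$, and it stays active on an interval of densities below one.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In 1991 Manna \cite{Manna} proposed a random counterpart to the sandpile of Bak, Tang and Wiesenfeld \cite{BTW}. It has become a standard model of self-organized criticality, and it gives its name to a universality class of absorbing-state phase transitions \cite{Lubeck}. The rigorous theory, however, has been built for two substitutes, the Stochastic Sandpile Model (SSM) and Activated Random Walk (ARW), which have an abelian property that Manna's model lacks. For the model itself it has remained open, to our knowledge in every dimension, whether activity dies out at low density and whether it can survive at any density below one. This paper answers both questions.

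A configuration is a function $\eta:\Z^d\to\N=\{0,1,2,\dots\}$ that counts particles. A site with two or more particles is unstable. When it topples, \emph{all} of its particles jump to independent, uniformly chosen neighbors. In the \emph{parallel Manna model} every unstable site topples at each time $t=1,2,\dots$, and in the \emph{sequential Manna model} each unstable site topples at rate one. The SSM differs from the sequential model only in that a toppling moves exactly two particles. That change makes the outcome independent of the order of the topplings \cite{Dhar,RS}. Under Manna's rule the order matters: a site that holds two particles and is about to receive a third ends with one particle if it topples first, and with none if it waits.

The system \emph{fixates} if every site topples finitely many times. For the SSM with i.i.d.\ Poisson initial data, fixation is governed by a critical density $\mu_c\leq1$. On $\Z$, Rolla and Sidoravicius \cite{RS} proved $\mu_c\geq1/4$, Podder and Rolla \cite{PR} proved $\mu_c\geq1/2$, and Hoffman, Hu, Richey and Rizzolo \cite{HHRR} proved $\mu_c<1$. In higher dimensions, $\mu_c>0$ is due to Sidoravicius and Teixeira \cite{ST}, and $\mu_c<1$ to Campailla, Forien and Taggi \cite{CFT}, who also gave a short proof of positivity. For ARW the bound $\mu_c<1$ is proved in \cite{BGH,HRR,FG,Hu,AFG}, and much more is known on $\Z$ \cite{HJJ}. All of these arguments rearrange the topplings, so they do not apply to Manna's rule.

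Write $T_t(x)$ for the number of topplings at $x$ up to time $t$. The three theorems below hold for the parallel Manna model, the sequential Manna model and the SSM.

\begin{theorem}\label{thm:main}
For every $d\geq1$ there is $\epsilon=\epsilon(d)>0$ with the following property. Let $(\eta_0(x))_{x\in\Z^d}$ be i.i.d.\ with mean $\mu$.
\begin{enumerate}
\item[(i)] If $\mu>1-\epsilon$ and $\p(\eta_0(0)\geq2)>0$, then a.s.\ every site topples infinitely often. If in addition $\eta_0(0)$ has an exponential moment, then $\liminf_{t\to\infty}\E T_t(0)/t>0$.
\item[(ii)] If $\mu<1/2$ and $\eta_0(0)$ has an exponential moment, then $\E T_\infty(0)<\infty$. In particular the system fixates a.s.
\end{enumerate}
\end{theorem}

For Poisson initial data the change of behavior therefore takes place inside $[1/2,1-\epsilon]$. Manna's model is not known to be monotone in $\mu$, and we do not prove that the change occurs at a single point. For the SSM, non-fixation is essentially the result of \cite{HHRR,CFT}, while (ii) extends the bound $\mu_c\geq 1/2$ of \cite{PR} to all dimensions.

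Simulations are run on finite versions of the model, and we treat both of the usual ones. The first is the fixed-energy model on the torus $\T=(\Z/N\Z)^d$.

\begin{theorem}\label{thm:torus}
There is $c=c(d)>0$ such that, for i.i.d.\ initial data with $\mu>1-\epsilon$ and $\p(\eta_0(0)\geq2)>0$, the probability that $\T$ has an unstable site at time $e^{cN^d}$ tends to one as $N\to\infty$. From any configuration with at most $\mu N^d$ particles, where $\mu<1/2$, the expected total number of topplings is at most $dN^{3d}/(1-2\mu)$.
\end{theorem}

The second is the driven chain of \cite{Manna} on the box $\{1,\dots,N-1\}^d$. One step adds a particle at a uniform site and runs the dynamics until no site is unstable. Particles that leave the box are lost.

\begin{theorem}\label{thm:driven}
There is $c=c(d)>0$ such that, for large $N$, every stationary law of the driven chain gives each configuration probability at most $e^{-cN^d}$. Under such a law the density lies in $[\epsilon,1-\epsilon]$ with probability at least $1-e^{-cN^d}$.
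\end{theorem}

Our starting point is the mechanism found in \cite{HHRR}. There, particles are moved one at a time, by the half-topplings of \cite{RS}, so that they make random walk excursions over a carpet of occupied sites. A particle may bounce between two adjacent sites, which changes the number of departures from them and nothing else \cite[Section 6.2]{HHRR}. This randomness makes the sandpile behave like ARW, and an estimate for a single block then outweighs the entropy of the flows between blocks.

Since we cannot reorder the dynamics, we apply this mechanism to a relaxed problem. We fix a target configuration and ask whether \emph{some} odometer, subject to a random constraint of ARW type, would produce it. The main new step is to show that the probability of this event is a supermartingale for the true dynamics, whatever the order of the topplings. The only feature of the toppling rule that enters is that a site never emits a single particle. A bounce turns this restriction into a definite loss of probability.

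Several other ingredients are borrowed. A different comparison with a variant of ARW, which uses the abelian property, is central to \cite{CFT}. Fixing the final configuration and decomposing the activity into excursions comes from \cite{FG,AFG}, and energy-entropy bounds for blocks go back to \cite{BGH}. Our sum over flows follows the cycle-popping order of Wilson \cite{Wilson}. The comparison of pivotal events is in the spirit of essential enhancements \cite{AG,Taggi}, and our block estimate on $\Z$ uses the drift of the hole from \cite{HRR}. Fixation is proved with the $H^{-1}$ norm, a classical tool for gradient systems \cite{CY}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Setup and outline}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $\one_x$ for the indicator of the site $x$ and $P$ for the transition operator of simple random walk. The positive constants $c,C$ may change from line to line and depend only on $d$, unless we say otherwise. We take $N\geq3$ and identify $\T$ with $\{0,\dots,N-1\}^d$.

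\subsection{Sandpile dynamics}

Give each site $x$ a stack of \textbf{instructions} $I_x(1),I_x(2),\dots$, which are independent uniform neighbors of $x$. The $j$th particle to leave $x$ goes to $I_x(j)$. In continuous time each site also has a rate one Poisson clock, and it topples if it is unstable when the clock rings. As usual, the history of a site up to time $t$ depends only on the data in an a.s.\ finite neighborhood. This neighborhood is determined by the clocks, and is deterministic in the parallel model. So the process on $\Z^d$ is well defined, commutes with translations, and is the local limit of the processes on $\T$.

Our main estimate holds for a much wider class of dynamics.

\begin{definition}
A \textbf{toppling procedure} on $\Lambda\subset\T$ is a sequence of configurations $\eta^{(i)}\in\N^\Lambda$, adapted to a filtration $(\mathcal F_i)$, in which the step from $\eta^{(i)}$ to $\eta^{(i+1)}$ is of one of two types. The type is $\mathcal F_i$-measurable.
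\begin{itemize}
\item In a \emph{toppling}, a site $x\in\Lambda$ and an integer $2\leq k\leq\eta^{(i)}(x)$ are chosen $\mathcal F_i$-measurably. Then $k$ particles move from $x$ to neighbors that are independent and uniform given $\mathcal F_i$. Those that leave $\Lambda$ are deleted.
\item In an \emph{input}, any finite number of particles, possibly none, is added to $\Lambda$.
\end{itemize}
We write $b^{(i)}\in\N^\Lambda$ for the total input during the first $i$ steps.
\end{definition}

Each of our three models, observed inside a box of $\Z^d$ or a subset of $\T$, is a toppling procedure. Particles arriving from outside count as input. In continuous time the steps are the clock rings in or next to $\Lambda$. A round of the parallel model is split into the topplings inside $\Lambda$, taken in a fixed order, followed by one input. In each of these topplings, $k$ is the number of particles that the site held at the start of the round.

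\subsection{Half-topplings}\label{sec:half}

We now set up the relaxed problem. A \textbf{charge} is a function $\sigma\in\Z^\Lambda$, which one should think of as the current configuration minus the target. Put $\tot(\sigma)=\sum_x\sigma(x)$. A \textbf{half-toppling} at $x$ moves one unit of charge from $x$ along the first unused instruction there, and deletes it if it leaves $\Lambda$. It may be performed whatever the sign of $\sigma(x)$. After $w(y)$ half-topplings at each $y\in\Lambda$, in any order, the charge is
\[
\sigma^w(x)=\sigma(x)-w(x)+\sum_{y\in\Lambda}\#\{1\leq j\leq w(y): I_y(j)=x\}.
\]
We call $w\in\N^\Lambda$ the \textbf{odometer}.

Suppose that each site $x$ has a set of \textbf{marks} $M_x\subset\N$. An odometer $w$ is a \textbf{solution} for $\sigma$ if $\sigma^w=0$ and $w(x)\in M_x$ for all $x$. The site $x$ is \textbf{forced} at $w$ if $\sigma^w(x)>0$ or $w(x)\notin M_x$. The next lemma is a form of the least action principle.

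\begin{lemma}\label{lem:least}
Let $w^*$ be a solution for $\sigma$ and let $w\leq w^*$. Then $\tot(\sigma^w)\geq0$, and no site $x$ with $w(x)=w^*(x)$ is forced at $w$. In particular, half-toppling a forced site keeps the odometer below $w^*$.
\end{lemma}

\begin{proof}
The amount of deleted charge is nondecreasing in the odometer, so $\tot(\sigma^w)\geq\tot(\sigma^{w^*})=0$. If $w(x)=w^*(x)$, then $w(x)\in M_x$. Moreover $x$ sends as much under $w$ as under $w^*$ and receives no more, so $\sigma^w(x)\leq0$.
\end{proof}

When the charge is identically zero, an \textbf{excursion} from $x$ consists of half-toppling $x$ and then repeatedly half-toppling the site with positive charge, as long as there is one. The positive unit performs a simple random walk until it returns to $x$ or leaves $\Lambda$. Every move after the first is forced. So if $w^*$ is a solution and the odometer is below $w^*$ after the first move, then it stays below $w^*$, and the excursion returns to $x$ without leaving $\Lambda$.

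\subsection{Outline}

Section \ref{sec:blocks} chooses the marks and states the supermartingale inequality, Lemma \ref{lem:compare}. It also states our main estimate, Proposition \ref{prop:target}: no toppling procedure has more than an exponentially small chance of reaching a given stable configuration once most sites have toppled. Section \ref{sec:flows} derives this estimate from Lemma \ref{lem:compare} and a bound for one block, Lemma \ref{lem:sbe}.

Section \ref{sec:boot} proves non-fixation by showing that a large toppled box keeps growing. Section \ref{sec:energy} proves fixation and completes the three theorems. The two deferred lemmas are proved in Sections \ref{sec:bounce} and \ref{sec:sbe}, which do not depend on Sections \ref{sec:boot} and \ref{sec:energy}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blocks and marks}\label{sec:blocks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $\Lambda$ is either the box $\{1,\dots,N-1\}^d$ or the punctured torus $\T\setminus\{0\}$. We also fix a set $Z\subset\Lambda$ of exceptional sites.

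\subsection{Special sites}

Let $L\geq4$ be an even integer, to be chosen in Section \ref{sec:flows}, and let $m=\lfloor N/L\rfloor$. The \textbf{blocks} are the cubes
\[
La+\{1,\dots,L-1\}^d,\qquad a\in\{0,\dots,m-1\}^d.
\]
The rest of $\T$ is the \textbf{wall} $W$. Distinct blocks are not adjacent, and $0\in W$. A block is \textbf{good} if $a\in\{1,\dots,m-2\}^d$ and the block does not meet $Z$. If $N$ is large in terms of $L$ and $|Z|\leq N^d/(4L^d)$, then
\begin{equation}\label{eq:geometry}
|W|\leq 2dN^d/L,\qquad \#\{\text{good blocks}\}\geq\tfrac12(N/L)^d.
\end{equation}

A site is \textbf{special} if it lies in a good block and is even, meaning that the sum of its coordinates is even. Let $S$ be the set of special sites. Every neighbor of a special site belongs to $\Lambda\setminus S$.

\subsection{The comparison function}

Set $q=(2d)^{-5}$. For $x\in S$ let $R_x$ be a random subset of $\N$ that contains each integer independently with probability $1-q$. These sets are independent of each other and of the instructions. Given $A\subset S$, define marks by
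\begin{equation}\label{eq:marks}
M_x=\begin{cases}
\N, & x\in\Lambda\setminus S,\\
R_x\cap[2,\infty), & x\in A,\\
\{0\}\cup(R_x\cap[2,\infty)), & x\in S\setminus A.
\end{cases}
\end{equation}
The set $A$ will consist of the special sites that have yet to topple. The value $1$ is excluded at special sites because a site cannot emit just one more particle. The elements of $R_x$ play the part of sleep instructions in an ARW with a high sleep rate. Define
\[
F(\sigma,A)=\p\big(\sigma\text{ has a solution with the marks \eqref{eq:marks}}\big).
\]
The zero odometer shows that $F(0,\emptyset)=1$.

\begin{lemma}\label{lem:compare}
Let $\sigma\in\Z^\Lambda$, $A\subset S$, $x\in\Lambda$ and $k\geq2$. If $x\in S$, assume that $\sigma(x)\geq k-1$. Let $\sigma'$ be the random charge obtained from $\sigma$ by $k$ half-topplings at $x$. Then
\[
\E F(\sigma',A\setminus\{x\})\leq F(\sigma,A).
\]
\end{lemma}

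The proof is given in Section \ref{sec:bounce}.

\subsection{Bounds on nearly full configurations}

\begin{proposition}\label{prop:target}
There are $c_1,\delta_0>0$ and $N_0$, depending only on $d$, such that the following holds for $N\geq N_0$. Let $b,\xi\in\N^\Lambda$, and suppose that $|Z|\leq\delta_0N^d$ and $\xi\leq1$ on $\Lambda\setminus Z$. Then for every toppling procedure on $\Lambda$,
\[
\p\big(\exists\, i:\ \eta^{(i)}=\xi,\ b^{(i)}=b,\text{ and all of }\Lambda\setminus Z\text{ has toppled by step }i\big)\leq e^{-2c_1N^d}.
\]
\end{proposition}

We prove this in the next section. We will mostly use it through the following consequence. Let
\[
\Defects_i=\sum_{x\in\Lambda}|\eta^{(i)}(x)-1|+\#\{x\in\Lambda: x\text{ has not toppled by step }i\}.
\]

\begin{corollary}\label{cor:defects}
There is $\delta=\delta(d)\in(0,1)$ such that for $N\geq N_0$, every $b\in\N^\Lambda$ and every toppling procedure on $\Lambda$,
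\[
\p\big(\exists\, i:\ \Defects_i\leq\delta N^d\text{ and } b^{(i)}=b\big)\leq e^{-c_1N^d}.
\]
\end{corollary}

\begin{proof}
The number of pairs $(\xi,Z')$ with $\xi\in\N^\Lambda$, $Z'\subset\Lambda$ and $\|\xi-1\|_1+|Z'|\leq\delta N^d$ is at most
\begin{equation}\label{eq:count}
\delta^{-\delta N^d}\sum_{\xi,Z'}\delta^{\|\xi-1\|_1+|Z'|}\leq\left(\delta^{-\delta}\,\frac{(1+\delta)^2}{1-\delta}\right)^{N^d}\leq e^{c_1N^d},
\end{equation}
provided that $\delta\leq\delta_0$ is small enough. Apply Proposition \ref{prop:target} to each pair with $Z=Z'\cup\{x:\xi(x)\geq2\}$, and sum.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Particle flows through the wall}\label{sec:flows}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Summing over the flows}

For $K\subset W$, consider the relaxed problem on the whole torus $\T$, with marks $\{0\}$ on $K$, marks $R_x$ at $x\in S$, and marks $\N$ elsewhere. Let $\Pi(K)$ be the probability that the zero charge has a solution.

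\begin{lemma}\label{lem:wall}
For every $\sigma\in\Z^\Lambda$ we have $F(\sigma,S)\leq\Pi(\{0\})\leq(2dL)^{|W|}\,\Pi(W)$.
\end{lemma}

\begin{proof}
Starting from $\sigma$, half-topple sites of positive charge until there are none. Suppose that $\sigma$ has a solution $w^*$ with the marks \eqref{eq:marks} for $A=S$. By Lemma \ref{lem:least} the procedure stops at an odometer $v\leq w^*$ with $\sigma^v\leq0$ and $\tot(\sigma^v)\geq0$, so that $\sigma^v=0$. Then $w^*-v$ is a solution for the zero charge, with the unused instructions and with marks $(R_x-v(x))\cap\N$ on $S$. It deletes no charge, so its extension by zero is a solution on $\T$ that vanishes at the origin. The procedure does not look at the sets $R_x$. Hence, given its history, the unused instructions and the shifted marks have the law of the original instructions and of the sets $R_x$. This proves the first inequality.

Now let $0\in K\subset W$ and $s\in W\setminus K$. Let $p$ be the probability that a random walk from $s$ hits $K$ before returning to $s$. Fix $j\geq0$, run $j$ excursions from $s$ on $\T$, and let $v$ be the resulting odometer. Suppose that the problem defining $\Pi(K)$ has a solution $w^*$ with $w^*(s)=j$. Then $v\leq w^*$ by Section \ref{sec:half}, so all $j$ excursions avoid $K$. Moreover $w^*-v$ vanishes on $K\cup\{s\}$ and is a solution for the unused instructions and shifted marks. As before these have the original law, and summing over $j$ gives
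\begin{equation}\label{eq:onesite}
\Pi(K)\leq\sum_{j\geq0}(1-p)^j\,\Pi(K\cup\{s\})=p^{-1}\,\Pi(K\cup\{s\}).
\end{equation}

We add the sites of $W$ to $K$ one at a time. If $d\geq2$, then $W$ is connected, so we may always take $s$ adjacent to $K$, and $p\geq1/(2d)$. If $d=1$, we take the sites in increasing order. Then $s$ is within distance $L$ of $K$, and $p\geq1/(2L)$ by gambler's ruin. Iterating \eqref{eq:onesite} proves the second inequality.
\end{proof}

\subsection{Single block estimate}

Consider the relaxed problem on the cube $B=\{1,\dots,L-1\}^d$, with independent marks distributed as $R_x$ at the even sites and marks $\N$ at the odd sites. Let $\pi_L$ be the probability that the zero charge has a solution.

\begin{lemma}\label{lem:sbe}
There is $c_2=c_2(d)>0$ such that $\pi_L\leq\exp(-c_2L^d/\log L)$ for all even $L\geq4$.
\end{lemma}

This is proved in Section \ref{sec:sbe}. We now deduce the main estimate.

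\begin{proof}[Proof of Proposition \ref{prop:target}]
If a solution vanishes on $W$, then no block receives charge from outside, so the restriction to each block is a solution there. Different blocks have independent instructions and marks. By Lemmas \ref{lem:wall} and \ref{lem:sbe} and by \eqref{eq:geometry},
\[
F(\sigma,S)\leq(2dL)^{|W|}\,\pi_L^{\#\{\text{good blocks}\}}\leq\exp\left(N^d\left[\frac{2d\log(2dL)}{L}-\frac{c_2}{2\log L}\right]\right)
\]
for every $\sigma$. Fix $L$ so that the bracket is negative, call its value $-2c_1$, and put $\delta_0=1/(4L^d)$.

Let $A_i$ be the set of special sites that have not toppled by step $i$. Define
\[
\sigma_i=\eta^{(i)}+b-b^{(i)}-\xi,\qquad X_i=F(\sigma_i,A_i)\,\one\{b^{(i)}\leq b\}.
\]
An input changes neither $\sigma_i$ nor $A_i$, so it cannot increase $X_i$. A toppling of $k$ particles at $x$ acts on $\sigma_i$ as $k$ half-topplings. If $b^{(i)}\leq b$ and $x\in S$, then $x\notin Z$, and so $\sigma_i(x)\geq\eta^{(i)}(x)-1\geq k-1$. Lemma \ref{lem:compare} therefore shows that $(X_i)$ is a nonnegative supermartingale.

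We have $X_0=F(\sigma_0,S)\leq e^{-2c_1N^d}$. On the event in the proposition, $X_i=F(0,\emptyset)=1$ for some $i$. The maximal inequality for nonnegative supermartingales finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Independent starting configurations}\label{sec:boot}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove the first assertion of Theorem \ref{thm:main}(i). Corollary \ref{cor:defects} is useful only once most sites have toppled. As in \cite[Section 5]{HHRR}, we arrange this by induction on nested boxes, but here the induction must not reorder the topplings.

We work on $\Z^d$. Let $\Fix$ be the event of fixation, and let $u(x)$ be the total number of jumps out of $x$. On $\Fix$ the configuration converges pointwise to some $\eta_\infty\leq1$.

\subsection{Mass balance}

The first lemma says that a net loss of particles around $z$, or a large activity near $z$, forces $z$ to topple.

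\begin{lemma}\label{lem:balance}
Let $D\subset\Z^d$ be finite and let $z\in D$. Let $\phi(x)$ be the probability that a random walk from $x$ hits $z$ before $D^c$, and let $\psi=-\log(1-\phi/2)$. For any initial configuration and any $\lambda>0$, the probability that $\Fix$ occurs and
\[
u(z)<\sum_x\psi(x)\big(\eta_0(x)-\eta_\infty(x)\big)+\frac12\sum_{y\notin D}u(y)P\phi(y)-\lambda
\]
is at most $e^{-\lambda}$.
\end{lemma}

\begin{proof}
Let $g=1-\phi/2$, and list in order the jumps out of sites in or adjacent to $D$, breaking ties in a fixed way. After each of them evaluate
\[
X=\prod_x g(x)^{\eta(x)-\eta_0(x)}\left(\frac{g(x)}{Pg(x)}\right)^{v(x)},
\]
where $\eta$ is the current configuration and $v(x)$ counts the jumps out of $x$ so far. No other jump affects $X$. A jump from $x$ to $y$ multiplies $X$ by $g(y)/Pg(x)$, which has conditional mean one. So $X$ is a positive martingale started at one, and $\sup\log X\leq\lambda$ with probability at least $1-e^{-\lambda}$.

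The function $\log(g/Pg)$ vanishes on $D\setminus\{z\}$, is at least $-1$ at $z$, and is at least $P\phi/2$ outside $D$. On $\Fix$, inserting these bounds into the final value of $\log X$ gives the lemma.
\end{proof}

\subsection{Growth on nested boxes}

Let $Q_r=\{-r,\dots,r\}^d$, and let $G$ be the Green function of random walk killed on leaving $Q_{2r}$. We use the following standard estimates (see \cite{LL}). For large $r$ and all $y,z\in Q_{r+1}$,
\begin{equation}\label{eq:green}
G(y,z)\geq cr^{2-d},\qquad G(z,z)\leq Cr,\qquad \sum_xG(x,z)\leq Cr^2.
\end{equation}
Take $D=Q_{2r}$ and $z\in Q_{r+1}$ in Lemma \ref{lem:balance}. Then $\phi=G(\cdot,z)/G(z,z)$ and $\phi/2\leq\psi\leq\phi\leq1$. So there is $c_3=c_3(d)\in(0,1)$ such that $\Psi=\sum_x\psi(x)$ satisfies
\begin{equation}\label{eq:psi}
\Psi\geq c_3r,\qquad \min_{Q_r}\psi\geq c_3r^{-d}\Psi.
\end{equation}
With $\delta$ from Corollary \ref{cor:defects}, we now fix
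\[
\epsilon=c_3\delta/4.
\]

\begin{lemma}\label{lem:growth}
Let $\nu$ be a law on $\N$ with mean greater than $1-\epsilon$. There are $\kappa>0$ and $r_1$, depending on $d$ and $\nu$, with the following property. If the law of $\eta_0$ stochastically dominates $\nu^{\otimes\Z^d}$, then for $r\geq r_1$,
\[
\p\Big(\Fix,\ \min_{Q_r}u>0,\ \min_{Q_{r+1}}u<\kappa r\Big)\leq e^{-\kappa r}.
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\nu$. Fix $z\in Q_{r+1}$. By a union bound over $z$, it is enough to show that $u(z)\geq cr$ on $\Fix\cap\{\min_{Q_r}u>0\}$, outside an event of probability $e^{-cr}$. There are two cases.

\textbf{Case I}: $u(y)>r^{2d+1}$ for some $y\in Q_{r+1}$. We may assume $y\neq z$. Apply Lemma \ref{lem:balance} with $D=Q_{2r}\setminus\{y\}$ and $\lambda=r$. Here $P\phi(y)$ is the probability that a walk from $y$ hits $z$ before it returns to $y$ or leaves $Q_{2r}$. A union bound over the visits to $y$ gives
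\[
G(y,z)/G(z,z)\leq G(y,y)\,P\phi(y),
\]
and so $P\phi(y)\geq cr^{-d}$ by \eqref{eq:green}. Since $\psi\leq1$ and $\eta_\infty\leq1$, we obtain
\[
u(z)\geq-|Q_{2r}|+cr^{d+1}-r\geq r
\]
for large $r$. Summed over $y$, the exceptional probability is at most $|Q_{r+1}|e^{-r}$.

\textbf{Case II}: $u\leq r^{2d+1}$ on $Q_{r+1}$. The process inside $Q_r$ is a toppling procedure on a box, with $N=2r+2$. Its total input is supported on the $Cr^{d-1}$ boundary sites and is at most $dr^{2d+1}$ at each. It therefore has at most $\exp(Cr^{d-1}\log r)$ possible values. Apply Corollary \ref{cor:defects} to each value. All sites of $Q_r$ topple, and the final configuration in $Q_r$ is reached after finitely many steps. So, outside an event of probability $e^{-cr^d}$, the configuration $\eta_\infty$ has at least $\delta r^d$ empty sites in $Q_r$. For $D=Q_{2r}$, \eqref{eq:psi} then gives
\[
\sum_x\psi(x)\eta_\infty(x)\leq(1-c_3\delta)\Psi=(1-4\epsilon)\Psi.
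\]
Truncate $\nu$ to a bounded law whose mean still exceeds $1-\epsilon$. Since $\sum_x\psi(x)^2\leq\Psi$, Hoeffding's inequality gives
\[
\p\Big(\sum_x\psi(x)\eta_0(x)<(1-\epsilon)\Psi\Big)\leq e^{-c\Psi}.
\]
Now Lemma \ref{lem:balance} with $\lambda=\epsilon\Psi$ yields $u(z)\geq2\epsilon\Psi\geq2\epsilon c_3r$, outside an event of probability $e^{-cr}$.
\end{proof}

\begin{proof}[Proof of non-fixation in Theorem \ref{thm:main}(i)]
Let $\nu$ be the law of $\eta_0(0)$, and choose $r_0\geq r_1$ with $\sum_{r\geq r_0}e^{-\kappa r}<1$. Condition on the event that $\eta_0\geq2$ throughout $Q_{r_0}$, which has positive probability. The conditional law dominates $\nu^{\otimes\Z^d}$, and under it $u>0$ on $Q_{r_0}$.

Suppose that $\Fix$ occurs and that the event of Lemma \ref{lem:growth} fails for every $r\geq r_0$. By induction, $u\geq\kappa r$ on $Q_{r+1}$ for all such $r$. Then $u(0)=\infty$, which contradicts $\Fix$. So the conditional probability of $\Fix$ is less than one, and hence $\p(\Fix)<1$. Since $\Fix$ is a translation-invariant event of i.i.d.\ data, $\p(\Fix)=0$.

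Finally, a.s.\ every stack contains each neighbor infinitely often. If a site topples infinitely often, then each of its neighbors receives infinitely many particles and also topples infinitely often. Thus all sites do.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy and finite systems}\label{sec:energy}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Energy}

For $f:\T\to\mathbb R$ with sum zero, let $\mathcal E(f)=\langle f,(I-P)^{-1}f\rangle\geq0$. By Thomson's principle, if $\theta$ is a flow on the edges of $\T$ with divergence $f$, then
\begin{equation}\label{eq:thomson}
\mathcal E(f)\leq2d\sum_e\theta(e)^2.
\end{equation}
For a toppling, we write $n$ for the number of particles at the site just before it, and $k$ for the number that move. Thus $2\leq k\leq n$. Rounds of the parallel model are split into single topplings as before.

\begin{lemma}\label{lem:energy}
Run any of the three models on $\T$ from a fixed $\eta_0$. Let $\rho:\T\to[0,\beta]$ have the same sum as $\eta_0$. Then for every $t<\infty$,
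\[
\E\sum_{\text{topplings up to time }t}k\,(n-1-2\beta)\leq\mathcal E(\eta_0-\rho).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ solve $(I-P)\Gamma=\one_0-N^{-d}$, so that $\mathcal E(f)=\sum_{x,y}f(x)\Gamma(x-y)f(y)$. If $Y$ is a uniform neighbor of $x$, then
\[
\E\,\mathcal E(f+\one_Y-\one_x)-\mathcal E(f)=-2f(x)+2\big(\Gamma(0)-P\Gamma(0)\big)\leq2-2f(x).
\]
Apply this with $f=\eta-\rho$ to each of the $k$ jumps of a toppling. The expected change of $\mathcal E(\eta-\rho)$ is at most
\[
\sum_{j=0}^{k-1}\big(2-2(n-j-\beta)\big)=k(k+1+2\beta-2n)\leq-k(n-1-2\beta).
\]
Given the clocks, the number of steps up to time $t$ is bounded. Sum over these steps and use $\mathcal E\geq0$.
\end{proof}

\begin{lemma}\label{lem:background}
Let $\eta_0$ be i.i.d.\ on $\T$ with an exponential moment and mean $\mu<\beta$, and let $N$ be a power of two. On the event $H_N=\{\sum_x\eta_0(x)\leq\beta N^d\}$ one can choose $\rho$ as in Lemma \ref{lem:energy}, depending only on $\eta_0$, so that
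\[
\E[\mathcal E(\eta_0-\rho);H_N]\leq C'N^d,
\]
where $C'$ does not depend on $N$.
\end{lemma}

\begin{proof}
Starting from the whole torus, split a dyadic cube into its $2^d$ children whenever $\eta_0$ has average at most $\beta$ on every child. This ends in a partition into cubes with average at most $\beta$. On each part let $\rho$ be the average of $\eta_0$.

Inside a part $Q$, the function $\eta_0-\rho$ is the divergence of a flow on a spanning tree that carries at most $\beta|Q|$ on each edge. By \eqref{eq:thomson}, $\mathcal E(\eta_0-\rho)\leq2d\beta^2\sum|Q|^3$, where the sum is over the parts with $|Q|>1$. Each such part has a child with average above $\beta$. For a given dyadic cube $Q$, a Chernoff bound shows that this has probability at most $2^de^{-c'|Q|}$, with $c'>0$ independent of $N$. There are at most $N^d$ dyadic cubes of each size, and summing over the sizes proves the lemma.
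\end{proof}

Write $T_t^N(0)$ for the number of topplings at the origin of $\T$ up to time $t$. Under the natural coupling it equals $T_t(0)$ with probability tending to one as $N\to\infty$. Both are bounded by the number of clock rings at the origin, or of rounds, up to time $t$. So $T^N_t(0)\to T_t(0)$ in $L^1$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Take $\beta\in(\mu,1/2)$. Each term in Lemma \ref{lem:energy} is at least $2(1-2\beta)$. By Lemma \ref{lem:background} and translation invariance,
\[
2(1-2\beta)\,\E[T_t^N(0);H_N]\leq C'.
\]
Since $\p(H_N)\to1$, we conclude by letting $N\to\infty$ and then $t\to\infty$.
\end{proof}

\subsection{The torus}

Let $\Excess_t=\sum_{x\in\T}(\eta_t(x)-1)_+$, and put $c_4=c_1/(5d)$.

\begin{lemma}\label{lem:excess}
Let $\eta_0$ be i.i.d.\ with $\mu>1-\epsilon$ and $\p(\eta_0(0)\geq2)>0$. For every $\alpha>0$ there is $t_0$ such that
\[
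\liminf_{N\to\infty}\p\big(\Excess_t\geq\delta N^d/8\text{ for all }t\in[t_0,e^{c_4N^d}]\big)\geq1-\alpha.
\]
\end{lemma}

\begin{proof}
By Section \ref{sec:boot} we can choose $t_0$ with $\p(T_{t_0}(0)=0)<\alpha\delta/2$ on $\Z^d$. By Markov's inequality, for large $N$, with probability at least $1-\alpha$ at most $\delta N^d/2$ sites of $\T$ have not toppled by time $t_0$. With probability tending to one, there are at least $(1-\epsilon)N^d$ particles, and the origin topples at most $2e^{c_4N^d}$ times by time $e^{c_4N^d}$. We work on these events.

If there are at least $2N^d$ particles, then $\Excess_t\geq N^d$ for all $t$. Otherwise view the process as a toppling procedure on $\T\setminus\{0\}$. Up to time $e^{c_4N^d}$, its total input lies in a fixed set of size at most
\[
\big(4N^de^{c_4N^d}+1\big)^{2d}\leq e^{c_1N^d/2}.
\]
By Corollary \ref{cor:defects}, outside an event of probability $e^{-c_1N^d/2}$, there are more than $\delta N^d$ defects throughout this period. For $t\geq t_0$ the untoppled sites account for at most $\delta N^d/2$ of them. Since $\epsilon\leq\delta/4$,
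\[
2\,\Excess_t=\sum_x|\eta_t(x)-1|+\sum_x(\eta_t(x)-1)\geq(\delta/2-\epsilon)N^d\geq\delta N^d/4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
The first statement follows from Lemma \ref{lem:excess}, since $\alpha$ is arbitrary. For the second, apply Lemma \ref{lem:energy} with $\rho$ constant and $\beta=\mu$. Each term is at least $2(1-2\mu)$, and a flow on a spanning tree of $\T$ gives $\mathcal E(\eta_0-\rho)\leq2dN^{3d}$. Let $t\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}(i)]
Take $\beta=\mu+1$. There is $C_\beta$ such that $k(n-1-2\beta)\geq n-C_\beta$ whenever $2\leq k\leq n$. For integer $t$, and conditionally on $\eta_0$, the expected sum of $n$ over the topplings up to time $t$ is at least the expectation of $\int_0^t\Excess_s\,ds$. This is because every unstable site topples at rate one, or once in each round. By Lemmas \ref{lem:energy} and \ref{lem:background},
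\[
C_\beta N^d\,\E T_t^N(0)\geq\E\left[\int_0^t\Excess_s\,ds;\ H_N\right]-C'N^d.
\]
Apply Lemma \ref{lem:excess} with $\alpha=1/2$ and let $N\to\infty$. We get $C_\beta\,\E T_t(0)\geq\delta(t-t_0)/16-C'$, which proves the claim.
\end{proof}

\subsection{The driven chain}

\begin{proof}[Proof of Theorem \ref{thm:driven}]
Each relaxation ends a.s., since a particle makes only finitely many jumps before it leaves the box. Start the chain from a stationary law $\pi$, and condition on the sites of the first $t$ additions. The chain is then a toppling procedure, and its total input $b$ after $t$ additions is fixed. If $b\geq2$ everywhere, then every site has toppled by the end of the $t$th relaxation. Proposition \ref{prop:target} with $Z=\emptyset$ gives
\[
\pi(\xi)\leq e^{-2c_1N^d}+\p(\min b<2)
\]
for every stable $\xi$. The last term tends to zero as $t\to\infty$.

By \eqref{eq:count}, at most $e^{c_1N^d}$ stable configurations have density above $1-\epsilon$. By symmetry the same bound holds for density below $\epsilon$. Together these have probability at most $2e^{-c_1N^d}$.
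\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounces and the comparison lemma}\label{sec:bounce}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to Lemma \ref{lem:compare}. Toppling $k$ particles at a special site $x$ has two effects on its marks. The value $k$ becomes a mark for certain, which helps to find a solution, and the value $k+1$ stops being a mark, which hurts. We show that the second effect dominates.

\subsection{An auxiliary chain}

Fix $\sigma$, $A$ and $x\in S$, and use the marks \eqref{eq:marks} at all sites other than $x$. In stage $0$, half-topple forced sites other than $x$, always taking the first in some fixed order, until there are none. In stage $j\geq1$, half-topple $x$ once and then do the same. Let $w_j$ be the odometer at the end of stage $j$, and set
\[
\zeta_j=\sigma^{w_j},\qquad U_j=\{y\in S\setminus\{x\}:w_j(y)=0\}.
\]
If a stage never ends, then from that stage on we put $(\zeta_j,U_j)$ in a cemetery state, where $\zeta_j\neq0$ by convention. Outside the cemetery, $\zeta_j\leq0$ away from $x$, and both $U_j$ and $\tot(\zeta_j)$ are nonincreasing in $j$.

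\begin{lemma}\label{lem:stages}
For any choice of $M_x\subset\N$, the charge $\sigma$ has a solution if and only if $\zeta_j=0$ for some $j\in M_x$.
\end{lemma}

\begin{proof}
If $\zeta_j=0$ and $j\in M_x$, then $w_j$ is a solution. Conversely, let $w^*$ be a solution and let $j=w^*(x)$. By Lemma \ref{lem:least} the odometer stays below $w^*$ during stages $0,\dots,j$, so these stages end. The same lemma gives $\zeta_j(x)\leq0$ and $\tot(\zeta_j)\geq0$. As $\zeta_j\leq0$ away from $x$, it follows that $\zeta_j=0$.
\end{proof}

This proof is valid for arbitrary marks at the other sites.

\begin{lemma}\label{lem:markov}
The sequence $(\zeta_j,U_j)$ is a time-homogeneous Markov chain, independent of $R_x$. For this chain started at $(0,U)$, let
\[
h(U)=\p\big(\zeta_j\neq0\text{ for all }j\in R_x\cap[1,\infty)\big).
\]
Then $h(U)\leq h(U')$ whenever $U\subset U'$.
\end{lemma}

\begin{proof}
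To decide whether $y$ is forced, we look only at its charge and at whether its current odometer value is a mark. So at the end of stage $j$ we have not examined the unused instructions, the sets $R_y\cap(w_j(y),\infty)$, or $R_x$.

For $y\in S\setminus\{x\}$, consider the shifted marks $(M_y-w_j(y))\cap\N$. They contain $0$, because $y$ is not forced, and they contain each integer from $2$ on independently with probability $1-q$. If $y\in U_j$, they do not contain $1$. If $y\notin U_j$, then $w_j(y)\geq2$, and they contain $1$ independently with probability $1-q$. Thus the conditional law of the future depends only on $(\zeta_j,U_j)$.

By Lemma \ref{lem:stages}, $h(U)$ is the probability that the zero charge has no solution, when the marks at $x$ are $R_x\cap[1,\infty)$ and the other marks are as just described. Enlarging $U$ only removes marks, so it can only increase this probability.
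\end{proof}

\subsection{Inserting a bounce}

Let $J=\inf\{j:\zeta_j=0\}$, and define
\[
a_j=\E[h(U_j);J=j].
\]

\begin{lemma}\label{lem:bounce}
For every $j\geq1$ we have $a_{j+1}\geq(2d)^{-2}a_j$.
\end{lemma}

\begin{proof}
For a state $(\zeta,U)$, let $f(\zeta,U)$ be the value of $\E[h(U_1);\zeta_1=0]$ for the chain started there. By the Markov property,
\begin{equation}\label{eq:aj}
a_j=\E[f(\zeta_{j-1},U_{j-1});J\geq j].
\end{equation}
Suppose that $\zeta\neq0$ and $f(\zeta,U)>0$. We claim that the chain stays at $(\zeta,U)$ for one step with probability at least $(2d)^{-2}$.

One stage can lead from $\zeta$ to $0$. A stage does not increase the total charge, and it lowers the charge at $x$ by at most one. Hence $\tot(\zeta)\geq0$ and $\zeta(x)\leq1$. Since $\zeta\leq0$ away from $x$, at most one site other than $x$ has nonzero charge. The site $x$ has $2d\geq2$ neighbors, all in $\Lambda\setminus S$, so one of them, say $y$, has $\zeta(y)=0$.

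With probability $(2d)^{-2}$, the next instruction at $x$ points to $y$ and the next instruction at $y$ points to $x$. In that case, after the first move of the stage, $y$ is the only forced site other than $x$. After the second move the charge is $\zeta$ again. As $M_y=\N$, the stage ends there, with $U$ unchanged. This proves the claim.

On $\{J\geq j\}$ we have $\zeta_{j-1}\neq0$, so $J\geq j+1$ if the chain stays put in stage $j$. Therefore
\[
a_{j+1}\geq\E\big[f(\zeta_{j-1},U_{j-1});\ J\geq j,\ (\zeta_j,U_j)=(\zeta_{j-1},U_{j-1})\big]\geq(2d)^{-2}a_j,
\]
by \eqref{eq:aj} and the claim.
\end{proof}

\subsection{Proof of Lemma \ref{lem:compare}}

Perform the $k$ half-topplings with the first $k$ instructions at $x$. Then $\E F(\sigma',A\setminus\{x\})$ is the probability that $\sigma$ has a solution when $M_x$ is replaced by
\[
M_x'=\begin{cases}\{k,k+1,\dots\},&x\notin S,\\ \{k\}\cup(R_x\cap[k+2,\infty)),&x\in S,\end{cases}
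\]
and the other marks are unchanged. If $x\notin S$, then $M_x'\subset M_x$, and we are done.

Let $x\in S$. Let $\mathrm{Gain}$ be the event that there is a solution with $M'_x$ but none with $M_x$, and let $\mathrm{Loss}$ be the event that there is one with $M_x$ but none with $M_x'$. We must show that $\p(\mathrm{Gain})\leq\p(\mathrm{Loss})$. We read both events through Lemma \ref{lem:stages}.

Since $M_x'\setminus M_x\subset\{k\}$, on $\mathrm{Gain}$ we have $\zeta_k=0$, $k\notin R_x$, and $\zeta_j\neq0$ for all $j>k$ in $R_x$. Also $\zeta_j(x)\geq\sigma(x)-j$, so $J\geq\sigma(x)\geq k-1$. When $\zeta_k=0$ we have $J\leq k$ and $U_k\subset U_J$. By Lemma \ref{lem:markov},
\[
\p(\mathrm{Gain})\leq q\,\E[h(U_k);\zeta_k=0]\leq q\,\E[h(U_J);J\leq k]=q(a_{k-1}+a_k).
\]

On the other hand, $\mathrm{Loss}$ occurs if $J=k+1$, $k+1\in R_x$, and $\zeta_j\neq0$ for all $j>k+1$ in $R_x$. Hence
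\[
\p(\mathrm{Loss})\geq(1-q)\,a_{k+1}.
\]

As $k-1\geq1$, Lemma \ref{lem:bounce} gives $a_{k-1}+a_k\leq\big((2d)^4+(2d)^2\big)a_{k+1}$. The proof is complete because $(2d)^4+(2d)^2+1\leq(2d)^5=1/q$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Single block estimate}\label{sec:sbe}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It remains to prove Lemma \ref{lem:sbe}. We start from the zero charge and the zero odometer on $B=\{1,\dots,L-1\}^d$. To \textbf{inspect} an even site $x$ means to check whether its current odometer value lies in $R_x$, and to run an excursion from $x$ if it does not. The inspection \textbf{fails} if this excursion leaves $B$. If it does not fail, the charge is zero again afterwards.

Every move made in an inspection is forced. So if a solution exists, then by Lemma \ref{lem:least} no inspection in any sequence of inspections fails, and only finitely many excursions are run.

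\begin{proof}[Proof of Lemma \ref{lem:sbe}]
We consider two cases.

\textbf{Case I}: $d\geq2$. Inspect each even site once, in a fixed order, stopping at the first failure. When $x$ is inspected, the set $R_x$ has not yet been examined. So, given the past, an excursion is run with probability $q$. It uses fresh instructions, and it leaves $B$ with probability $1/G_B(x,x)$, where $G_B$ is the Green function of $B$. For $d\geq2$ we have $G_B(x,x)\leq C\log L$; see \cite{LL}. There are at least $cL^d$ even sites, so
\[
\pi_L\leq\left(1-\frac{q}{C\log L}\right)^{cL^d}\leq\exp(-c_2L^d/\log L).
\]

\textbf{Case II}: $d=1$. We use a pointer $i$, which starts at $1$, and we repeatedly inspect the site $2i$. If no excursion is run, the pointer moves to $i+1$. Otherwise it moves to the least $i'$ such that the excursion half-toppled $2i'$. We stop at the first failure, or when the pointer reaches $L/2$. If a solution exists, then the pointer reaches $L/2$.

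Between two inspections of the site $2i$, that site is half-toppled. Indeed, either the first inspection runs an excursion from $2i$, or the pointer moves to the right and can return only after an excursion that visits $2i$. So each inspection tests an integer that has not been tested before at that site, and it runs an excursion with conditional probability $q$.

Continue a failed excursion on $\Z$ until it returns to its starting point. Then, until we stop, the pointer follows a random walk with i.i.d.\ steps $X$. Here $X=1$ with probability $1-q$, and otherwise $X=-H$, where $H\geq0$ and, by gambler's ruin,
\[
\p(H\geq \ell)=\frac12\cdot\frac1{2\ell},\qquad \ell\geq1.
\]
Since $\E H=\infty$, the bounded variable $\max(X,-\ell_0)$ has negative mean for some $\ell_0$. So there is $\gamma>0$, not depending on $L$, with $\E e^{\gamma X}\leq1$. The maximal inequality gives
\[
\pi_L\leq e^{-\gamma(L/2-1)}\leq e^{-\gamma L/4},
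\]
which is stronger than the stated bound.
\end{proof}

\end{document}
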